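\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sJ}{\mathscr{J}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\m}{\mathfrak{m}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}

\begin{document}

\title{Basis divisors and syzygies of polarized abelian varieties}
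\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Lozovanu's numerical criterion for global generation, property $(N_p)$ and the vanishing of $K_{p,1}$ on a polarized abelian threefold. The singular divisor that the problem calls for is obtained from a translation-invariant minimization problem, which forces its log canonical center to be a subgroup. No case analysis is needed. The argument works in every dimension, with the constants conjectured by Ito and Lozovanu.
\end{abstract}

\maketitle

\section*{Introduction}

The syzygies of a projective variety $X$ are recorded by Koszul cohomology. For line bundles $P,Q$ on $X$ and $V=H^0(X,Q)$, the group $K_{i,q}(X,P;Q)$ is the middle cohomology of
\begin{multline*}
\Lambda^{i+1}V\otimes H^0(P+(q-1)Q)\longrightarrow \Lambda^{i}V\otimes H^0(P+qQ)\\
\longrightarrow \Lambda^{i-1}V\otimes H^0(P+(q+1)Q).
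\end{multline*}
An ample, globally generated line bundle $L$ has property $(N_p)$ if $K_{i,q}(X,\sO_X;L)=0$ for $0\leq i\leq p$ and $q\geq 2$. Property $(N_{-1})$ is global generation itself.

On an abelian variety, the $(p+3)$-rd power of any ample line bundle has property $(N_p)$, by Pareschi \cite{P00}. Ito \cite{I18} and Lozovanu \cite{Lo18} proposed a criterion for a bundle that need not be a power, in terms of its degrees on abelian subvarieties. The main theorem of \cite{Lo18} concerns a complex polarized abelian threefold $(A,L)$. For $p\geq 0$ it gives $(N_p)$, and $K_{p,1}(A,L;dL)=0$ for $d\geq 2$, provided that
\[
(L^3)>59(p+2)^3,\qquad (L^2\cdot S)>4(p+2)^2,\qquad (L\cdot C)>2(p+2)
\]
for all abelian surfaces $S$ and elliptic curves $C$ in $A$. It also gives global generation when these three degrees exceed $27$, $4$ and $1$. Both assertions are contained in the three-dimensional case of the following statement, which is the conjectured criterion.

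\begin{maintheorem}\label{thm:A}
Let $(A,L)$ be a complex polarized abelian variety and $p\geq -1$ an integer. Assume that
\[
(L^{g'}\cdot A')\ >\ \big((p+2)\,g'\big)^{g'}
\]
for every abelian subvariety $A'\subseteq A$ of dimension $g'\geq 1$, including $A$. Then $L$ is globally generated. If $p\geq 0$, then $L$ has property $(N_p)$ and $K_{p,1}(A,L;dL)=0$ for all $d\geq 1$.
\end{maintheorem}

The closest earlier results are due to Ito and Jiang. Ito proved Theorem~\ref{thm:A} for threefolds \cite{I22}. He uses the basepoint-freeness threshold of Jiang--Pareschi \cite{JP20} and Caucci \cite{C20}, separate arguments for log canonical centers that are curves and surfaces, and Helmke's method of cutting down centers. Jiang \cite{J22} obtained $(N_p)$ in every dimension with $2(p+2)$ in place of $p+2$, using subadjunction and generic vanishing; see also \cite{J23}. As far as we know, the conjectured constants had not been reached for arbitrary $(A,L)$ of dimension at least four.

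In these proofs, as in \cite{Lo18}, the hard part is to deal with log canonical centers that are not abelian. We choose the divisor so that such centers never appear.

\begin{maintheorem}\label{thm:B}
Let $B$ be an ample $\QQ$-divisor on a complex abelian variety $A$ of dimension $g\geq 1$, with $(B^g)>g^g$. Then there are a rational number $0<t<1$, an effective $\QQ$-divisor $D\equiv tB$ and an abelian subvariety $Z\subsetneq A$, possibly $\{0\}$, such that $(A,D)$ is log canonical and $\sJ(A,D)=\sI_Z$.
\end{maintheorem}

This also settles the conjecture on singular divisors made in \cite{Lo18}; see Remark~\ref{rem:real}.

\subsection*{Strategy of the proof}
Fix a very ample divisor $H$ proportional to $B$, and a large integer $m$. For a divisorial valuation, add up its values on a basis of sections of a line bundle $M\equiv mH$. Maximize this sum over bases, and then minimize it over $M$. We look at the valuations for which the result is largest compared with the log discrepancy. Their centers are permuted by translations. Since one basis can be adapted to two valuations at once, the components of an intersection of two such centers are again such centers. So a smallest center through the origin is a subgroup. Adapting the bases to $H$ as well splits off a multiple of $H$, and removing it gives the constant $g^g$. Iterating Theorem~\ref{thm:B} produces a chain of abelian subvarieties, and Theorem~\ref{thm:A} follows from Nadel vanishing along the chain.

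Apart from basic facts on log resolutions and abelian varieties, the only inputs are Nadel vanishing and Kawamata's lemma on intersections of log canonical centers. We need no Newton--Okounkov bodies, Seshadri constants, differentiation, degree bounds for curves, adjunction on centers or generic vanishing.

Several of the ideas come from K-stability. Basis divisors and their thresholds are due to Fujita--Odaka \cite{FO18} and Blum--Jonsson \cite{BJ20}, and bases adapted to two filtrations were exploited by Abban--Zhuang \cite{AZ22}. Zhuang \cite[Section~3]{Z21} used them to intersect minimizing centers on Fano varieties, and Proposition~\ref{prop:center} is modelled on his argument. Splitting off a general divisor from a basis divisor appears in Liu--Xu--Zhuang \cite[Section~3]{LXZ22}. A different minimization over bases and valuations underlies the preprint \cite{OA26} on Fujita's conjecture, which we do not use. Section~\ref{sec:syzygies} adapts the method of Lazarsfeld--Pareschi--Popa \cite{LPP11}, which was applied to $K_{p,1}$ in \cite{Lo18} by way of \cite{ELY16}. Induction on abelian subvarieties is used in \cite{Lo18,I22,J22}. What we add is the translation-invariant minimization problem, and the observation that its minimal centers are cosets.

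\section{Preliminary results}

We work over the complex numbers. In this section $X$ is a smooth projective variety. The material is standard, and our references are \cite[Chapter~9]{PAG} and \cite[Section~2.3]{KM98}.

\subsection{Log canonical centers and multiplier ideals}
A \emph{divisor over} $X$ is a prime divisor $E$ on a smooth projective birational model $Y\to X$, identified with its valuation $\ord_E$. Its \emph{center} is its image in $X$, and its \emph{log discrepancy} is $a(E)=1+\ord_E(K_{Y/X})\geq 1$.

Let $\fa\neq 0$ be an ideal sheaf and $c>0$ a rational number. The pair $(X,\fa^c)$ is \emph{log canonical} (lc) if $c\ord_E(\fa)\leq a(E)$ for all $E$. In that case the divisors giving equality are its \emph{lc places}, and their centers are its \emph{lc centers}. For $\fa\neq\sO_X$, the largest $c$ for which the pair is lc is the threshold $\lct(\fa)$.

Log canonicity can be tested on the finitely many components of the simple normal crossing divisor of one log resolution, and every lc center lies in the center of an lc place among these components. In particular $\lct(\fa)$ is a positive rational number, and $(X,\fa^{\lct(\fa)})$ has an lc place.

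The same terms apply to an effective $\QQ$-divisor $D$. If $(X,D)$ is lc, then the multiplier ideal $\sJ(X,D)$ is the ideal of the reduced union of the lc centers. We use three published results.

\begin{itemize}
\item \textbf{Intersections} \cite[Proposition~1.5]{Ka97}. If $(X,D)$ is lc, then every irreducible component of the intersection of two lc centers is an lc center.
\item \textbf{Nadel vanishing} \cite[Theorem~9.4.8]{PAG}. If $P$ is a line bundle and $P-D$ is ample, then $H^i(X,\omega_X\otimes P\otimes\sJ(X,D))=0$ for $i>0$.
\item \textbf{Products} \cite[Proposition~9.5.22]{PAG}. For effective $\QQ$-divisors $D_1,D_2$ on smooth varieties $X_1,X_2$, the multiplier ideal of $\mathrm{pr}_1^*D_1+\mathrm{pr}_2^*D_2$ is $\sJ(X_1,D_1)\boxtimes\sJ(X_2,D_2)$.
\end{itemize}

\subsection{Ideals generated by sections of a line bundle}
The first lemma shows, in particular, that the statement on intersections also holds for lc pairs $(X,\fa^c)$.

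\begin{lemma}[\textbf{From ideals to divisors}]\label{lem:bertini}
Suppose that $(X,\fa^c)$ is lc and that $\fa\otimes P$ is globally generated for a line bundle $P$. Then there is an effective $\QQ$-divisor $D\equiv cP$ such that $(X,D)$ is lc, with the same lc places.
\end{lemma}

\begin{proof}
Replacing $(\fa,P,c)$ by $(\fa^n,P^{\otimes n},c/n)$, we may assume $c<1$. Let $\mu\colon Y\to X$ be a log resolution with $\fa\cdot\sO_Y=\sO_Y(-F)$, and let $\Gamma\in|P|$ be given by a general section of $\fa\otimes P$. Write $\mu^*\Gamma=F+\Gamma'$. By Bertini's theorem, $cF-K_{Y/X}+\Gamma'$ has simple normal crossing support and coefficients at most $1$. Its log discrepancies are therefore nonnegative, which means that
\[
0\ \leq\ \ord_E(\Gamma')\ \leq\ e(E):=a(E)-c\ord_E(\fa)
\]
for every $E$. For $D=c\Gamma$, the number $a(E)-\ord_E(D)=e(E)-c\ord_E(\Gamma')$ thus lies between $(1-c)e(E)$ and $e(E)$.
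\end{proof}

\begin{lemma}[\textbf{Finiteness of thresholds}]\label{lem:finite}
Fix a line bundle $P$. Then $\lct(\fa)$ takes only finitely many values on the ideals $0\neq\fa\subsetneq\sO_X$ for which $\fa\otimes P$ is globally generated.
\end{lemma}

\begin{proof}
Each such ideal is defined by a tuple of $h^0(P)$ sections of $P$, so all of them occur in one algebraic family. Let $T$ be a smooth irreducible locally closed set of nonzero tuples, and take a log resolution of the universal ideal on $X\times T$. By generic smoothness, over a dense open subset of $T$ it restricts to log resolutions on the fibers, all with the same orders of vanishing and discrepancies. The threshold is constant on this open set, and we conclude by noetherian induction. (Compare the proof of \cite[Theorem~3.1]{DK01}.)
\end{proof}

\section{Basis divisors on abelian varieties}\label{sec:basis}

In this section $A$ is an abelian variety of dimension $g\geq 2$, and $H$ is a very ample prime divisor on $A$. Fix an integer $m\geq 1$, and let $\sM$ be the set of line bundles numerically equivalent to $mH$. Every $M\in\sM$ has
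\[
h^0(A,M)\ =\ N\ :=\ m^g(H^g)/g!\,.
\]
Recall that numerically equivalent ample line bundles on $A$ are translates of each other. In particular, every line bundle numerically equivalent to $H$ is globally generated.

\subsection{A translation-invariant order of vanishing}
For a divisor $E$ over $A$ and $M\in\sM$, define the nonnegative integers
\[
\sigma(E,M)=\sum_{j\geq 1}\dim\{s\in H^0(M)\mid \ord_E(s)\geq j\},\qquad
\sigma(E)=\min_{M\in\sM}\sigma(E,M).
\]
Translations permute $\sM$. Hence $\sigma(E)$, like $a(E)$, does not change when $E$ is translated.

A \emph{basis divisor} of $M$ is a divisor $D=\sum_{i=1}^N\mathrm{div}(s_i)\equiv mNH$, where $s_1,\dots,s_N$ is a basis of $H^0(M)$. It satisfies
\begin{equation}\label{eq:basis}
\ord_E(D)\ =\ \sum_{j\geq 1}\#\{i\mid\ord_E(s_i)\geq j\}\ \leq\ \sigma(E,M).
\end{equation}
Equality holds if the basis is \emph{adapted} to $E$, meaning that each subspace $\{\ord_E\geq j\}$ is spanned by some of the $s_i$.

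For any two divisors $E,F$ over $A$ there is a basis adapted to both. This is linear algebra: refine the two filtrations to complete flags and apply the Bruhat decomposition, or see \cite[Lemma~3.1]{AZ22}. Choose such a basis for every $M\in\sM$, call its divisor $D_M$, and set
\[
\fa_{E,F}\ =\ \sum_{M\in\sM}\sO_A(-D_M)\ \subseteq\ \sO_A .
\]

\begin{lemma}[\textbf{One ideal for two valuations}]\label{lem:ideal}
The sheaf $\fa_{E,F}\otimes\sO_A((mN+1)H)$ is globally generated. Every divisor $G$ over $A$ satisfies $\ord_G(\fa_{E,F})\leq\sigma(G)$, with equality for $G=E$ and for $G=F$.
\end{lemma}

\begin{proof}
Each $\sO_A((mN+1)H-D_M)$ is numerically equivalent to $H$, so it is globally generated. This gives the first claim. The second follows from \eqref{eq:basis}, because $\ord_G(\fa_{E,F})=\min_M\ord_G(D_M)$.
\end{proof}

\subsection{Optimal divisors and their centers}
Let $E_0$ be the exceptional divisor of the blow-up of the origin. It has $a(E_0)=g$ and $\sigma(E_0)\geq N-1>0$. Put
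\[
c\ =\ \inf\Big\{\frac{a(E)}{\sigma(E)}\ \Big|\ \sigma(E)>0\Big\}\ \leq\ \frac{g}{\sigma(E_0)},
\]
and call a divisor $E$ over $A$ \emph{optimal} if $a(E)=c\,\sigma(E)$. Translates of optimal divisors are optimal. By Lemma~\ref{lem:ideal}, all divisors $E,F,G$ over $A$ satisfy
\begin{equation}\label{eq:key}
c\ord_G(\fa_{E,F})\ \leq\ c\,\sigma(G)\ \leq\ a(G).
\end{equation}

\begin{proposition}[\textbf{Minimal centers are cosets}]\label{prop:center}
The number $c$ is positive and rational, and optimal divisors exist. If $Z$ has the smallest dimension among their centers, then $Z$ is a translate of a proper abelian subvariety of $A$.
\end{proposition}

\begin{proof}
If $\sigma(E)>0$, then \eqref{eq:key} and Lemma~\ref{lem:ideal} give
\[
c\ \leq\ \lct(\fa_{E,E})\ \leq\ a(E)/\sigma(E).
\]
So $c$ is the infimum of these thresholds. They form a finite set by Lemmas~\ref{lem:finite} and~\ref{lem:ideal}. Hence $c=\lct(\fa_{E,E})$ for some $E$, and $c$ is positive and rational. By \eqref{eq:key}, every pair $(A,\fa_{E,F}^c)$ is lc, and all its lc places are optimal. As one of these pairs has an lc place, optimal divisors exist.

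Now let $E$ be an optimal divisor whose center $Z$ has the smallest possible dimension. After a translation we may assume $0\in Z$. Given $z\in Z$, let $F$ be the translate of $E$ by $-z$, with center $Z-z$. Both $E$ and $F$ are optimal, so by Lemma~\ref{lem:ideal} both are lc places of $(A,\fa_{E,F}^c)$. Their centers meet at the origin. By Kawamata's result, any component of $Z\cap(Z-z)$ is an lc center of this pair, and hence the center of an optimal divisor. Minimality of $\dim Z$ forces $Z-z=Z$. Thus the irreducible closed subset $Z\subsetneq A$ is a subgroup.
\end{proof}

\subsection{Counting sections}
We now keep $H$ fixed and let $m$ grow. Write $\ell=(H^g)^{1/g}$, so that $N=(m\ell)^g/g!$.

\begin{lemma}[\textbf{Two lower bounds}]\label{lem:count}
As $m\to\infty$,
\[
\sigma(E_0)\geq\Big(\frac{g}{g+1}+o(1)\Big)\ell mN
\qquad\text{and}\qquad
\sigma(H)\geq\Big(\frac{1}{g+1}+o(1)\Big)mN .
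\]
\end{lemma}

\begin{proof}
Let $M\in\sM$ and $n=\lfloor m\ell\rfloor$. Vanishing to order $j$ at the origin imposes at most $\binom{j+g-1}{g}$ linear conditions, so
\[
\sigma(E_0,M)\ \geq\ \sum_{j=1}^{n}\Big(N-\binom{j+g-1}{g}\Big)\ =\ nN-\binom{n+g}{g+1}.
\]
Here $nN\sim\ell mN$ and $\binom{n+g}{g+1}\sim \ell mN/(g+1)$. Similarly,
\[
\sigma(H,M)\ \geq\ \sum_{j=1}^{m-1}h^0(M-jH)\ =\ N\sum_{j=1}^{m-1}\Big(1-\frac jm\Big)^g\ \sim\ \frac{mN}{g+1}.
\]
Neither bound depends on $M$.
\end{proof}

\section{Syzygies vs. chains of singular divisors}\label{sec:syzygies}

The method of \cite{LPP11} asks for one divisor whose multiplier ideal is the ideal $\m_0$ of the origin. It works equally well when $\m_0$ only has a filtration whose quotients are multiplier ideals on abelian subvarieties.

\begin{proposition}[\textbf{Vanishing along a chain}]\label{prop:chain}
Let $(A,L)$ be a polarized abelian variety, $p\geq-1$ an integer, and
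\[
A=A_0\supsetneq A_1\supsetneq\dots\supsetneq A_r=\{0\}
\]
a chain of abelian subvarieties. Suppose that for each $j<r$ there is an effective $\QQ$-divisor $D_j\equiv t_jL|_{A_j}$ on $A_j$ with
\[
0<t_j<\frac1{p+2}\qquad\text{and}\qquad \sJ(A_j,D_j)=\sI_{A_{j+1}/A_j}.
\]
Then $L$ is globally generated. Moreover $K_{i,q}(A,bL;dL)=0$ whenever $0\leq i\leq p$, $d\geq 1$ and $b+(q-1)d\geq 1$.
\end{proposition}

\begin{proof}
\textbf{Step 1: global generation.} Let $L'$ be a translate of $L$. Since $t_j<1$, Nadel vanishing on $A_j$ shows that the restriction $H^0(A_j,L')\to H^0(A_{j+1},L')$ is onto. Composing these maps, we see that $L'$ has a section not vanishing at the origin. As $L'$ is an arbitrary translate, $L$ is globally generated.

\smallskip
\textbf{Step 2: vanishing on a product.} Put $n=i+1\leq p+1$ and $e=b+(q-1)d\geq 1$. Let $x_0,\dots,x_n$ be the projections of $X=A^{n+1}$, and let $y_s=x_s-x_0$ for $1\leq s\leq n$. Define
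\[
P=x_0^*L^{\otimes e}\otimes\bigotimes_{s=1}^n x_s^*L^{\otimes d},\qquad
\sK=\bigotimes_{s=1}^n y_s^*\m_0 .
\]
We claim that $H^1(X,P\otimes\sK)=0$.

In the coordinates $(x_0,y_1,\dots,y_n)$ we have $\sK=\sO_A\boxtimes\m_0\boxtimes\dots\boxtimes\m_0$. The filtration $0=\sI_{A_0}\subset\sI_{A_1}\subset\dots\subset\sI_{A_r}=\m_0$ has quotients $\sJ(A_j,D_j)$, and $\boxtimes$ is exact in each variable. So $\sK$ has a finite filtration with quotients
\[
\sO_A\boxtimes\sJ(A_{j_1},D_{j_1})\boxtimes\dots\boxtimes\sJ(A_{j_n},D_{j_n})\ =\ \sJ\Big(Y,\sum_{s}y_s^*D_{j_s}\Big),
\]
where $Y$ is the abelian subvariety $A\times A_{j_1}\times\dots\times A_{j_n}$ in these coordinates. By Nadel vanishing on $Y$, it suffices to show that the class $P-\sum_s t_{j_s}y_s^*L$ is ample on $X$.

Let $|v|^2$ be the positive definite Hermitian form of $L$ on $T_0A$. The form of our class, in the original coordinates, is
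\[
e|v_0|^2+d\sum_{s=1}^n|v_s|^2-\sum_{s=1}^n t_{j_s}|v_s-v_0|^2 .
\]
It is positive definite, because $e,d\geq 1$, each $t_j$ is less than $1/(n+1)$, and
\[
\sum_{s=1}^n|v_s-v_0|^2\leq\sum_{0\leq s<s'\leq n}|v_s-v_{s'}|^2=(n+1)\sum_{s=0}^n|v_s|^2-\Big|\sum_{s=0}^n v_s\Big|^2 .
\]
This proves the claim.

\smallskip
\textbf{Step 3: Koszul cohomology.} Let $V=H^0(A,L^{\otimes d})$, and let $W$ be the kernel of the evaluation map $V\otimes\sO_A\to L^{\otimes d}$, which is onto by Step~1. Let $\Delta\subset A\times A$ be the diagonal. The sheaf $\sI_\Delta\otimes\mathrm{pr}_2^*L^{\otimes d}$ is flat over the first factor. Its derived direct image there is the vector bundle $W$, by the ideal sequence of $\Delta$ and the vanishing of the higher cohomology of $L^{\otimes d}$. Since $X$ is the $n$-fold fiber product of $A\times A$ over the first factor, the K\"unneth formula gives
\[
Rx_{0*}(P\otimes\sK)\ =\ W^{\otimes n}\otimes L^{\otimes e}.
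\]
By Step~2 this bundle has no $H^1$, and the same holds for its direct summand $\Lambda^{i+1}W\otimes L^{\otimes e}$. Twisting the exact sequence
\[
0\to\Lambda^{i+1}W\to\Lambda^{i+1}V\otimes\sO_A\to\Lambda^iW\otimes L^{\otimes d}\to 0
\]
by $L^{\otimes e}$, we find that
\[
\Lambda^{i+1}V\otimes H^0(L^{\otimes e})\ \longrightarrow\ H^0(\Lambda^iW\otimes L^{\otimes(e+d)})
\]
is onto. The target is the kernel of the Koszul differential on $\Lambda^iV\otimes H^0(L^{\otimes(e+d)})$. Hence $K_{i,q}(A,bL;dL)=0$.
\end{proof}

\section{Proofs of the main results}

\subsection{Singular divisors}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $g=1$, take $D$ to be the origin and $t=1/\deg B$. Let $g\geq 2$. By Bertini's theorem we can write $B\equiv\tau H$, where $\tau\in\QQ_{>0}$ and $H$ is a very ample prime divisor with $0\notin H$. In the notation of Section~\ref{sec:basis}, the hypothesis reads $g/\ell<\tau$.

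\smallskip
\textbf{Step 1: the choice of $m$.} Put $k=mN+1-\sigma(H)$. This is positive, since a basis divisor adapted to $H$ has class $mNH$ and contains $\sigma(H)H$. By Lemma~\ref{lem:count},
\[
ck\ \leq\ \frac{g\,\big(mN+1-\sigma(H)\big)}{\sigma(E_0)}\ \leq\ \frac g\ell+o(1).
\]
Fix $m$ so large that $ck<\tau$. By Proposition~\ref{prop:center} and a translation, there is an optimal divisor $E$ whose center $Z$ is a proper abelian subvariety, of smallest dimension among the centers of optimal divisors.

\smallskip
\textbf{Step 2: removing $H$.} By Lemma~\ref{lem:ideal} we can write
\[
\fa_{E,H}\ =\ \sO_A(-\sigma(H)H)\cdot\fb
\]
for an ideal $\fb$, and $\fb\otimes\sO_A(kH)$ is globally generated. Since $\fb\supseteq\fa_{E,H}$, inequality \eqref{eq:key} shows that $(A,\fb^c)$ is lc and that all its lc places are optimal. Since $0\in Z\setminus H$, we have $\ord_E(\fb)=\ord_E(\fa_{E,H})=\sigma(E)$. So $E$ is one of these lc places.

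\smallskip
\textbf{Step 3: tie-breaking.} Take a common log resolution of $\fb$ and $\sI_Z$ on which $E$ appears. Let $E_i$ be the components of its simple normal crossing divisor; $E$ is one of them. Write
\[
a_i=a(E_i),\qquad b_i=c\ord_{E_i}(\fb)\leq a_i,\qquad z_i=\ord_{E_i}(\sI_Z).
\]
Let $\lambda$ be the minimum of $a_i/z_i$ over the indices with $b_i=a_i$ and $z_i>0$. The divisor $E$ provides such an index. For all small rational $\epsilon>0$ and all $i$,
\[
(1-\epsilon)b_i+\epsilon\lambda z_i\ \leq\ a_i ,
\]
with equality exactly when $b_i=a_i=\lambda z_i$. Equality holds for at least one $i$. Whenever it holds, $E_i$ is optimal and its center lies in $Z$, so its center equals $Z$ by minimality.

For sufficiently divisible $n$, set $\mathfrak{d}=\fb^{\,n(1-\epsilon)c}\cdot\sI_Z^{\,n\epsilon\lambda}$. We have shown that $(A,\mathfrak{d}^{1/n})$ is lc and that the union of its lc centers is $Z$. Fix $k'>0$ with $\sI_Z\otimes\sO_A(k'H)$ globally generated. Lemma~\ref{lem:bertini} gives an effective $\QQ$-divisor
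\[
D\ \equiv\ \big((1-\epsilon)ck+\epsilon\lambda k'\big)H
\]
such that $(A,D)$ is lc and $\sJ(A,D)=\sI_Z$. For small $\epsilon$ the coefficient of $H$ is less than $\tau$, so $D\equiv tB$ with $0<t<1$.
\end{proof}

\begin{remark}\label{rem:real}
The conjecture in \cite{Lo18} allows an ample $\RR$-divisor $B$ and asks for $D\equiv B$. To get this form, apply Theorem~\ref{thm:B} to an ample $\QQ$-divisor $B'$ with $(B'^g)>g^g$ and $B-B'$ ample. Then add to $D$ a combination of general very ample divisors, with coefficients in $(0,1)$, representing the ample class $B-tB'$. By Bertini's theorem the pair stays lc and its multiplier ideal is unchanged.
\end{remark}

\subsection{Global generation and higher syzygies}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $B=\frac1{p+2}L$ and $A_0=A$. As long as $A_j\neq\{0\}$, the hypothesis allows us to apply Theorem~\ref{thm:B} to $(A_j,B|_{A_j})$. It gives an abelian subvariety $A_{j+1}\subsetneq A_j$ and an effective $\QQ$-divisor $D_j\equiv t_jL|_{A_j}$, with $0<t_j<\frac1{p+2}$ and $\sJ(A_j,D_j)=\sI_{A_{j+1}/A_j}$. The dimension drops at each step, so we obtain a chain as in Proposition~\ref{prop:chain}.

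Hence $L$ is globally generated. For $p\geq 0$, the case $b=0$, $d=1$, $q\geq 2$ of that proposition is property $(N_p)$. The case $b=q=1$, $i=p$ is the vanishing of $K_{p,1}(A,L;dL)$ for all $d\geq 1$.
\end{proof}

\end{document}
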